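\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb,amsthm,amsmath,enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defs}[thm]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\F}{\mathcal F}
\newcommand{\dd}{\mathsf d}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}

\title[Typical flows with a strongly non-conservative saddle]{Typical flows on surfaces with a strongly non-conservative saddle are Morse--Smale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the measure-theoretic version of Peixoto's theorem on closed orientable surfaces of arbitrary genus $g$. We find a constant $\Lambda(g)$ such that, in every monotone one-parameter family of vector fields, almost every field which has a saddle with eigenvalue ratio outside $[1/\Lambda,\Lambda]$ is Morse--Smale. No condition is imposed on the other zeros, on the rotation number or on the distortion of the Poincar\'e map, and the flow need not have sinks or sources. Consequently, Morse--Smale fields are prevalent among the $C^r$ fields with one such saddle, for $2\le r\le\infty$. The proof replaces renormalization by a holomorphic family of Kleinian groups. A strongly non-conservative saddle produces a short geodesic for complex parameters, and this is incompatible with the ending lamination of a transitive flow.
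\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the behaviour of a \emph{typical} flow on a surface, in the sense of Lebesgue measure on parameters. Non-trivial recurrence is expected to be exceptional in higher genus. We prove this as soon as one saddle of the flow is sufficiently far from preserving area. In \S~\ref{sec:history} we recall what is known on the torus and in higher genus, in \S~\ref{sec:results} we state our results, and in \S~\ref{sec:plan} we outline the proof.

\subsection{A historical overview}\label{sec:history}
\subsubsection{Recurrence and Morse--Smale flows}
An orbit is \emph{non-trivially recurrent} if it accumulates on itself in the past and in the future, and is neither a zero nor a closed orbit. Its closure is a \emph{quasiminimal}. The way in which quasiminimals sit in a surface is described by the structure theorem of Gutierrez \cite{Gut}. At the level of the Poincar\'e map, Fougeron, Schmidhuber and Ulcigrai \cite{FSU} decompose any generalized interval exchange transformation (GIET) into a domain of transition, periodic domains and quasiminimal domains.

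These theorems do not say how often quasiminimals occur. Peixoto \cite{Pei} proved that on a closed orientable surface the \emph{Morse--Smale} fields, which have none, are open and dense. However, an open and dense set of parameters can have small measure.

\subsubsection{Typical parameters on the torus}
For families of smooth circle diffeomorphisms with varying rotation number, the irrational parameters have positive measure, by the work of Arnold and Herman \cite{Her}. Singularities reverse the picture. The irrational parameters form a null set for the families of Cherry flows and maps with a flat piece studied by Boyd \cite{Boy} and Veerman \cite{Vee}, and for critical circle maps by \'Swi\k{a}tek \cite{Swi}. These proofs use the combinatorics of rotations together with expansion or distortion estimates.

\subsubsection{Higher genus}
Liousse \cite{Lio} showed that transversely affine foliations are Morse--Smale in the Baire generic sense. Ghazouani \cite{Gha} conjectured that the same holds almost everywhere for dilation surfaces, and a family of genus two was analysed in \cite{BFG}. The corresponding expectation for GIETs is discussed in \cite[\S 1.1.4]{FSU}. See \cite{MP} for Cherry flows in higher genus and \cite{GGY} for the renormalization of analytic GIETs.

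Smooth flows present an additional difficulty. A saddle with eigenvalue ratio $\lambda$ gives the Poincar\'e map a singularity $x\mapsto x^\lambda$. If ratios larger and smaller than $1$ coexist, the map has neither bounded distortion nor a Schwarzian derivative of constant sign. The hardest case is that of a flow whose zeros are all saddles, since there is then no sink or source to provide contraction.

\subsection{Overview of the main results}\label{sec:results}
\subsubsection{Some definitions}
Throughout, $M$ is a closed connected oriented surface of genus $g$ with a Riemannian metric. The \emph{ratio} of a saddle with eigenvalues $a>0>-b$ is $\lambda=b/a$. A flow is \emph{transitive} if it has a dense non-trivially recurrent orbit.

\begin{defs}\label{def:mon}
Let $X,Y$ be $C^2$ vector fields on $M$ with the same finite set of zeros $\Sigma$. Put $\dd(w)=\dist(w,\Sigma)$, or $\dd\equiv1$ if $\Sigma=\emptyset$. The family $X_t=X+tY$, $t\in\R$, is \emph{monotone} if $\det(X,Y)\geq \dd^2/C$ for some constant $C>0$.
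\end{defs}

This is a form of the rotated families of Duff \cite{Duf}. Every $C^2$ field $X$ with non-degenerate zeros belongs to one: take $Y=JX$, where $J$ is the rotation by $\pi/2$.

\subsubsection{Typical parameters are Morse--Smale}
Our main result is the following.

\begin{thm}[{\bf Morse--Smale theorem}]\label{thm:main}
For every $g$ there is $\Lambda=\Lambda(g)>1$ with the following property. In any monotone family on a surface of genus $g$, for Lebesgue almost every $t$ such that $X_t$ has a saddle with ratio outside $[1/\Lambda,\Lambda]$, the field $X_t$ is Morse--Smale.
\end{thm}

The hypothesis concerns the linear part at a single zero, and the family is not assumed to be generic. In the language of \cite{FSU}, the Poincar\'e maps have no quasiminimal domain at these parameters. Some hypothesis on the ratios is necessary: the directional flows of a translation surface with simple zeros give a monotone family in which all ratios equal $1$ and almost every flow is transitive.

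\subsubsection{Structure of the remaining parameters}
We deduce Theorem~\ref{thm:main} from a description of all the parameters outside a null set.

\begin{thm}[{\bf Structure theorem}]\label{thm:structure}
For almost every $t$ in a monotone family, one of the following holds:
\begin{enumerate}
\item $X_t$ is Morse--Smale;
\item $X_t$ is transitive, all its zeros are saddles, and all their ratios lie in $[1/\Lambda,\Lambda]$.
\end{enumerate}
\end{thm}

The main point is the bound on the ratios in (2). It is an a priori bound for typical transitive flows, and it depends on nothing but the genus.

\subsubsection{Prevalence}
Let $\mathfrak X^r(M)$ be the space of $C^r$ vector fields. A Borel subset is \emph{shy} if some compactly supported probability measure gives zero mass to all its translates \cite{HSY}. This is the standard notion of a null set in infinite dimension.

\begin{cor}\label{cor:prev}
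Let $r\ge2$ be an integer or $r=\infty$. Let $\mathcal U\subset\mathfrak X^r(M)$ be the open set of fields having a saddle with ratio outside $[1/\Lambda,\Lambda]$. The fields in $\mathcal U$ which are not Morse--Smale form a shy set.
\end{cor}

\subsubsection{Bounds for rotated fields}
The ratio of a saddle changes when the field is rotated, and we obtain the following estimate.

\begin{cor}\label{cor:rot}
Let $X$ be a $C^2$ field with non-degenerate zeros, let $p$ be a saddle and let $A=DX(p)$. The set of $\varphi\in[0,2\pi)$ for which $\cos\varphi\,X+\sin\varphi\,JX$ is not Morse--Smale has measure at most
\[
2\pi\left(\frac{\Lambda\,|\det A|}{(\tr A)^2+(\tr JA)^2}\right)^{1/2}.
\]
\end{cor}

Our results fall short of prevalence in the whole of $\mathfrak X^r(M)$ for $g\geq2$. We do not decide whether alternative (2) of Theorem~\ref{thm:structure} is shy, and our $\Lambda$ is not explicit; see \S~\ref{sec:remarks}.

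\subsection{Organization of the paper and overview}\label{sec:plan}
Section~\ref{sec:families} contains the facts on real parameters that we need. In Section~\ref{sec:complex} we let the parameter move into the upper half-plane. The complex field $X+\tau Y$ turns $M$ into a Riemann surface, and we embed these surfaces in a Bers slice. Complexifying the parameter in this way follows Arnold's complex rotation numbers for circle maps (see \cite{BG}). Exploiting boundary values on a set of positive measure is in the spirit of Kotani theory \cite{Kot}.

In Section~\ref{sec:ending} we show that, for almost every parameter with non-trivial recurrence, the flow determines the ending lamination of the limiting Kleinian group. In Section~\ref{sec:saddle} we mark two points near a saddle and consider the curve surrounding them. For complex parameters its length is $O(1/\log\lambda)$. For transitive real parameters its length is bounded below, by a theorem of Brock, Canary and Minsky. Since length is a harmonic function of the parameter, the two estimates bound $\lambda$. This gives the theorems in Section~\ref{sec:proofs}.

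\section{Monotone families of flows}\label{sec:families}
Fix a monotone family. We have $|X_t|,|Y|\le C\dd$ and $\det(X_t,Y)\ge\dd^2/C$, where constants may depend on $t$. Hence:
\begin{equation}\label{eq:frame}
\text{a vector of norm $O(\eta\,\dd(w))$ at $w$ has coordinates $O(\eta)$ in the frame $(X_t,Y)$.}
\end{equation}
At each $p\in\Sigma$ the quadratic form $w\mapsto\det(DX_t(p)w,DY(p)w)$ is positive definite. In particular the zeros are non-degenerate, and their indices do not depend on $t$.

\subsection{Kupka--Smale parameters}
A field is \emph{Kupka--Smale} if its zeros and closed orbits are hyperbolic and it has no saddle connection. The following lemma is classical in the theory of rotated fields.

\begin{lem}\label{lem:KS}
For almost every $t$, the field $X_t$ is Kupka--Smale.
\end{lem}
\begin{proof}
A non-degenerate zero $p$ fails to be hyperbolic only if $A=DX_t(p)$ has positive determinant and zero trace. In a suitable basis $A$ is then a multiple of a quarter turn. Writing $B=DY(p)$, the form $\langle w,Bw\rangle$ is therefore definite, so $\tr B\ne0$. Thus each zero is non-hyperbolic for at most one $t$.

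Along an orbit of $X_t$, the transverse displacement caused by varying $t$ has derivative equal, up to a non-zero factor, to
\[
\int e^{-\int_0^s\operatorname{div}X_t}\det(X_t,Y)\,ds>0.
\]
The same formula measures the splitting of a saddle connection. So each connection breaks at non-zero speed, and only countably many parameters have one. Likewise, the fixed points $w$ of local return maps lie on countably many $C^1$ graphs $t=f(w)$. Non-hyperbolic closed orbits correspond to critical points of $f$, and Sard's theorem applies.
\end{proof}

A Kupka--Smale field with no non-trivially recurrent orbit is Morse--Smale \cite[Ch.~4, \S 2]{PdM}. (By a theorem of Cherry \cite{Che}, one-sided non-trivial recurrence implies two-sided.) This settles the case of the sphere, so from now on $g\ge1$.

\subsection{The Poincar\'e map}\label{sec:poincare}
Let $X_t$ be Kupka--Smale with a non-trivially recurrent orbit. This orbit meets a closed transversal $\Gamma$. The first return map $T$ is defined on $\Gamma$ or on a finite union of open arcs, whose endpoints lie on stable separatrices \cite[Ch.~4, \S 2]{PdM}. Orbits starting near an endpoint pass by the corresponding saddle and follow an unstable separatrix back to $\Gamma$. By the $C^1$ linearization of planar saddles:
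\begin{itemize}
\item $T$ is H\"older continuous on each arc;
\item a point at distance $\epsilon$ from the endpoints returns in time at most $C(1+|\log\epsilon|)$.
\end{itemize}

If $X_t$ is moreover transitive, all its zeros are saddles. In this case $T$ is conjugate to a minimal interval exchange, since the semi-conjugacy of \cite{Gut} is injective when there is a dense orbit. Every separatrix is then dense, and the flow has a non-atomic invariant transverse measure of full support. We choose one and write $\F_t$ for the resulting measured foliation.

\subsection{A Diophantine property}
An \emph{$\eta$-path} for $X_t$ is a piecewise $C^1$ path in $M\setminus\Sigma$ whose velocity is everywhere a positive multiple of $X_{t+\theta}$ for some $|\theta|\le\eta$, depending on the point. If $t'-t>2\eta$, an $\eta$-path for $X_{t'}$ crosses an $\eta$-path for $X_t$ from right to left wherever they meet.

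A simple closed $\eta$-path is \emph{attached} if there are $\eta$-paths from it to a non-trivially recurrent point of $X_t$, and from such a point to it. Fix a norm on $H_1(M,\R)$.

\begin{lem}\label{lem:dioph}
For almost every $t$ and all sufficiently large $k$, the homology class $h$ of every attached $2^{-k}$-path for $X_t$ satisfies $\|h\|\ge k^2$.
\end{lem}
\begin{proof}
Fix $\eta=2^{-k}$ and an integral class $h$. Suppose that $N$ parameters, pairwise more than $2\eta$ apart, have attached $\eta$-paths in the class $h$. Any two of these curves have algebraic intersection zero and cross with constant sign, so they are disjoint. Each is transverse to some field of the family, so it does not bound a disc in $M\setminus\Sigma$. They therefore fall into at most $N_0=N_0(g,|\Sigma|)$ oriented isotopy classes of $M\setminus\Sigma$.

If $N>4N_0$, five of the curves are parallel with the same orientation. Any sequence of five distinct numbers has a monotone subsequence of length three. So two of the curves bound an annulus containing a third, whose parameter $t$ lies between theirs. The $\eta$-paths for $X_t$ cross both boundary curves inwards, or both outwards. Since the middle curve is attached, the annulus contains a forward or a backward half of a non-trivially recurrent orbit. This contradicts the Poincar\'e--Bendixson theorem.

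Thus the parameters associated with $(k,h)$ are covered by $4N_0$ intervals of length $4\eta$. There are $O(k^{4g})$ classes with $\|h\|<k^2$, and $\sum_k k^{4g}2^{-k}<\infty$. We conclude by the Borel--Cantelli lemma.
\end{proof}

\section{Complex parameters and Kleinian groups}\label{sec:complex}
\subsection{The complex structures}
Let $(\alpha,\beta)$ be the coframe dual to $(X,Y)$ on $M\setminus\Sigma$. For $\tau=t+i\eta$ in the upper half-plane $\HH$, we declare the form $\beta-\tau\alpha$, which annihilates $X+\tau Y$, to be of type $(1,0)$. This is the conformal class of the metric $g_\tau$ in which $(X_t,\eta Y)$ is orthonormal.

By Definition~\ref{def:mon} it has bounded dilatation with respect to the metric of $M$, so it defines a closed Riemann surface $M_\tau$. Its Beltrami coefficient with respect to $M_i$ is
\[
\frac{\tau-i}{\tau+i}\cdot\frac{\alpha-i\beta}{\alpha+i\beta}.
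\]
Let $P$ be the union of $\Sigma$ and two further points, and put $S=M\setminus P$. By the Ahlfors--Bers theorem, $\tau\mapsto M_\tau\setminus P$ is a holomorphic map to the Teichm\"uller space of $S$.

A \emph{curve} in $S$ will mean an essential, non-peripheral simple closed curve. We write $\ell_\tau$ for geodesic length in the complete hyperbolic metric of $M_\tau\setminus P$, and $\ell_*$ for geodesic length in a fixed finite-area hyperbolic metric on $S$.

\subsection{Limit groups}
Fix a further finite-area hyperbolic structure $Z$ on $S$. Let $\rho_\tau$ be the quasi-Fuchsian representation with top surface $M_\tau\setminus P$ and bottom surface $Z$. Write $\ell_\rho(\gamma)$ for the translation length of $\rho(\gamma)$.

We use the following facts from \cite{Ber}. The quasi-Fuchsian groups with bottom $Z$ form a bounded domain in a complex vector space, the \emph{Bers slice}. Its closure consists of discrete faithful representations whose bottom end is $Z$. Finally,
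\begin{equation}\label{eq:bers}
\ell_{\rho_\tau}(\gamma)\le 2\min\{\ell_\tau(\gamma),\ell_Z(\gamma)\}.
\end{equation}
Let $\omega_\tau$ be the harmonic measure on $\R$ seen from $\tau$. The first assertion below is a standard argument (compare \cite{Shi}).

\begin{lem}\label{lem:limit}
For almost every $t$, the limit $\rho_t=\lim_{\eta\to0}\rho_{t+i\eta}$ exists and has no accidental parabolics. For every curve $\gamma$ and every $\tau\in\HH$,
\begin{equation}\label{eq:poisson}
\ell_{\rho_\tau}(\gamma)=\int_\R\ell_{\rho_t}(\gamma)\,d\omega_\tau(t).
\end{equation}
\end{lem}
\begin{proof}
The map $\tau\mapsto\rho_\tau$ is bounded and holomorphic, so the limits exist by Fatou's theorem. If $\gamma\in\pi_1(S)$ is non-trivial and non-peripheral, the function $\tr^2\rho_\tau(\gamma)-4$ is bounded, holomorphic and nowhere zero. Its boundary values are therefore non-zero almost everywhere, and there are countably many $\gamma$.

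The function $\ell_{\rho_\tau}(\gamma)$ is the real part of the complex length, so it is harmonic. It is bounded by \eqref{eq:bers}, which gives \eqref{eq:poisson}.
\end{proof}

\subsection{Two theorems on Kleinian surface groups}
The first statement combines Brock's continuity theorem for the length of measured laminations \cite{Bro} with the description of unrealizable laminations by Thurston and Bonahon \cite{Bon}.

\begin{thm}\label{thm:brock}
Let $\rho_k\to\rho$ in the closure of a Bers slice, where $\rho$ has no accidental parabolics. Let $\gamma_k$ be curves such that $\ell_{\rho_k}(\gamma_k)/\ell_*(\gamma_k)\to0$. Then the top end of $\rho$ is degenerate, and its ending lamination is minimal and filling. It is the support of every limit of $\gamma_k/\ell_*(\gamma_k)$ in the space of measured laminations.
\end{thm}

For the second statement we recall the subsurface projections of Masur and Minsky \cite{MM}. We say that an essential subsurface $W$ is \emph{adjacent} to a curve $c$ if it is the annulus around $c$, or if it has $c$ as a boundary component and is not a pair of pants. We write $d_W$ for the distance between projections to the curve complex of $W$. The projection of $Z$ is that of a shortest marking.

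We use two standard properties, in which the bounds depend only on $S$.
\begin{enumerate}[label=(P\arabic*)]
\item Disjoint curves or arcs which meet $W$ essentially are at bounded $d_W$-distance.
\item If curves $\gamma_n$ converge projectively to a measured lamination with minimal filling support $\nu$, then $d_W(\gamma_n,\nu)$ is bounded for all $n\ge n(W)$.
\end{enumerate}

The next theorem is a consequence of the Length Bound Theorem of Brock, Canary and Minsky \cite{BCM} and of \cite[\S 9]{Min}. See \cite[\S 2]{BBCM} for the formulation in terms of projections.

\begin{thm}\label{thm:BCM}
For every $B$ there is $\epsilon=\epsilon(S,B)>0$ with the following property. Let $\rho$ be a Kleinian surface group with bottom end $Z$, whose top end is a filling lamination $\nu$. Let $c$ be a curve with $\ell_Z(c)\ge1$, such that $d_W(\nu,Z)\le B$ for every $W$ adjacent to $c$. Then $\ell_\rho(c)\ge\epsilon$.
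\end{thm}

\section{Recurrence and ending laminations}\label{sec:ending}
The goal of this section is to identify the top end of $\rho_t$ when $X_t$ has non-trivial recurrence. The set $P$ and the surface $Z$ are fixed.

\subsection{Closing a recurrent orbit}
We close the orbit after a time of order $L$, in such a way that the resulting curve has hyperbolic length $O(\sqrt L)$.

\begin{lem}\label{lem:closing}
For almost every $t$ and every quasiminimal $Q$ of $X_t$, there are numbers $\eta_k\to0$ and curves $\gamma_k\subset S$ such that:
\begin{enumerate}[label=\roman*)]
\item $\ell_{t+i\eta_k}(\gamma_k)=o(\ell_*(\gamma_k))$;
\item $\sup_{w\in\gamma_k}\dist(w,Q)\to0$;
\item if $Q=M$, then $i(\gamma_k,\F_t)=o(\ell_*(\gamma_k))$.
\end{enumerate}
Here $i$ is the geometric intersection number in $S$.
\end{lem}
\begin{proof}
Let $t$ satisfy Lemmas~\ref{lem:KS} and~\ref{lem:dioph}. Take $\Gamma$ and $T$ as in \S~\ref{sec:poincare}, and let $w_n=T^nw_0$, $n\in\mathbb Z$, be the intersections with $\Gamma$ of a non-trivially recurrent orbit which is dense in $Q$. Let $\eta$ be small. The constants below do not depend on $\eta$.

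\smallskip
\noindent{\it Step 1: a path with short return times.}
Fix a large exponent $K\ge 2$. If $w_n$ is at distance at least $\eta^K$ from the endpoints of the domain of $T$, join it to $w_{n+1}$ along its orbit. Otherwise, use the orbit of the point $w_n'$ of the same arc which is at distance $\eta^K$ from the nearby endpoint. By H\"older continuity, $|Tw_n'-w_{n+1}|\le\eta^2$ if $K$ is large enough. Connect this orbit segment to $w_n$ and $w_{n+1}$ by two slightly slanted segments in a fixed collar of $\Gamma$.

We obtain a path $x:\R\to M\setminus\Sigma$ with $\dot x=X_{t+\theta}$ and $|\theta|\le\eta$. It meets $\Gamma$ exactly at the points $w_n$, and it takes time at most $C|\log\eta|$ from one to the next. It lies within distance $o(1)$ of $Q$ as $\eta\to0$, because a replaced segment and its replacement follow the same two separatrices.

\smallskip
\noindent{\it Step 2: the first return along $Y$.}
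Let $\psi^u$ be the flow of $Y$. Call a pair $s<s'$ a \emph{return} if $x(s')=\psi^u(x(s))$ for some $|u|\le\eta$. Returns exist because the $w_n$ accumulate at $w_0$.

There is $c_0>0$ such that every return has $s'-s\ge c_0$. Indeed, on a ball around $w$ of radius a small fixed multiple of $\dd(w)$, the field $Y$ has a first integral which is strictly increasing along $x$. By compactness we can therefore choose a return $s_0<s_1$ such that $[s_0,s_1]$ contains no other return. Write $x(s_1)=\psi^u(x(s_0))$ and $L=s_1-s_0\ge c_0$.

If $\psi^v(x(s))=\psi^{v'}(x(s'))$ with $s\ne s'$ in $[s_0,s_1)$, then $|v-v'|>\eta$. Hence the map
\[
\Psi:[s_0,s_1)\times[-2\eta,2\eta]\to M,\qquad \Psi(s,v)=\psi^v(x(s)),
\]
is at most five-to-one. For $|v|\le\eta$ define
\[
\gamma^v(s)=\psi^{\,v-u(s-s_0)/L}(x(s)),\qquad s_0\le s\le s_1.
\]
This is a closed path, and it is simple by the choice of the return. For $|v|\le2\eta$ we have $\psi^v_*X_t=X_t+O(\eta\,\dd)$. So \eqref{eq:frame} gives
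\begin{equation}\label{eq:speed}
\partial_s\gamma^v=(1+O(\eta))X_t+O(\eta)Y,\qquad \partial_v\gamma^v=Y.
\end{equation}
In particular $\gamma^0$ is a $C_1\eta$-path for some $C_1\ge1$. It is attached, because it contains $x(s_0)$.

Take $\eta=\eta_k=2^{-k}/C_1$, and let $h$ be the common homology class of the $\gamma^v$ in $M$. By Lemma~\ref{lem:dioph}, $\|h\|\ge k^2$ for large $k$. Let $q$ be the number of times that $x|_{[s_0,s_1]}$ crosses $\Gamma$. All these crossings have the same sign, so $q\le C\|h\|$. By Step 1,
\begin{equation}\label{eq:L}
L\le Ck\|h\|.
\end{equation}

\smallskip
\noindent{\it Step 3: hyperbolic length.}
Let $\tau=t+i\eta$, and let $\varrho^2g_\tau$ be the hyperbolic metric of $M_\tau\setminus P$. Its area depends only on $S$. By \eqref{eq:speed}, in the metric $g_\tau$ the paths $\gamma^v$ have bounded speed, and $(s,v)\mapsto\gamma^v(s)$ has Jacobian at least $1/(2\eta)$. The Cauchy--Schwarz inequality and the bound on the multiplicity of $\Psi$ give
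\[
\int_{-\eta}^{\eta}\Bigl(\int_{\gamma^v}\varrho\Bigr)^2dv
\le CL\iint\varrho(\gamma^v(s))^2\,ds\,dv\le C'L\eta .
\]
So one of the $\gamma^v$ avoids $P$ and has hyperbolic length at most $C\sqrt L$. Call it $\gamma_k$. It is a curve in $S$ because $h\neq0$.

Simple closed geodesics stay in a compact part of $S$, so $\ell_*(\gamma_k)\ge\|h\|/C$. By \eqref{eq:L},
\[
\frac{\ell_\tau(\gamma_k)}{\ell_*(\gamma_k)}\le C\sqrt{\frac{k}{\|h\|}}\le\frac C{\sqrt k}.
\]
This proves i). Property ii) follows from Step 1.

\smallskip
\noindent{\it Step 4: transverse measure.}
Assume that $Q=M$. Push $\gamma_k$ along the orbits of $Y$ onto the loop formed by $x|_{[s_0,s_1]}$ and the closing segment of $Y$. This homotopy takes place in the image of $\Psi$. It avoids $\Sigma$, and it passes over the two other points of $P$ at most ten times in total.

So $\gamma_k$ is homotopic in $S$ to that loop with at most ten detours added, each going back and forth along a short segment of $Y$. The detours and the closing segment have bounded transverse measure. The path $x$ follows leaves of $\F_t$, except on at most $2q+2$ slanted segments. Each of these has transverse measure $o(1)$, uniformly, because the measure has no atoms. Hence $i(\gamma_k,\F_t)\le C+o(q)=o(\|h\|)$, which proves iii).
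\end{proof}

\subsection{The top end}
We can now apply Theorem~\ref{thm:brock}.

\begin{prop}\label{prop:ending}
For almost every $t$ and every quasiminimal $Q$ of $X_t$, the top end of $\rho_t$ is a minimal filling lamination $\nu_t$, and $Q$ meets every curve in $S$. If $Q=M$, then $\nu_t$ is the support of the measured lamination on $S$ which represents $\F_t$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:limit}, Lemma~\ref{lem:closing} i) and \eqref{eq:bers}, Theorem~\ref{thm:brock} applies to $\rho_{t+i\eta_k}\to\rho_t$. A subsequence of $\gamma_k/\ell_*(\gamma_k)$ therefore converges to a measured lamination $\mu$ with minimal filling support $\nu_t$.

A curve disjoint from $Q$ would be disjoint from $\gamma_k$ for large $k$, by ii). It would have zero intersection with $\mu$, which is impossible.

If $Q=M$, then $i(\mu,\F_t)=0$ by iii). A non-zero measured lamination which has zero intersection with a minimal filling one has the same support.
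\end{proof}

\begin{cor}\label{cor:trans}
For almost every $t$, the field $X_t$ is Morse--Smale or transitive.
\end{cor}
\begin{proof}
Choose a countable family of closed discs in $M\setminus\Sigma$, such that every non-empty open set contains one of them. For each disc, let $P$ consist of $\Sigma$ and two interior points of the disc. The boundary of the disc is then a curve in $S$, because $g\ge1$.

By Proposition~\ref{prop:ending}, for almost every $t$ every quasiminimal meets all these discs, and so equals $M$. If there is no quasiminimal, then $X_t$ is Morse--Smale for almost every such $t$, by Lemma~\ref{lem:KS}.
\end{proof}

\section{Saddles and short curves}\label{sec:saddle}
It remains to treat transitive parameters. In this section $g\geq2$ and all the zeros are saddles, so that $|\Sigma|=2g-2$. Fix a parameter $t_0$ and a saddle $p$. Choose positively oriented coordinates $(x,y)$ centred at $p$ in which
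\[
A=DX_{t_0}(p)=\begin{pmatrix}a&0\\0&-b\end{pmatrix},\qquad a,b>0,\qquad\lambda=b/a .
\]
For small $r>0$ consider the triangle $\Delta=\{|y|\le x\le r\}$. Its base $e=\{x=r\}\cap\Delta$ has endpoints $z^\pm=(r,\pm r)$. Let $e^+$ be the side from $p$ to $z^+$.

There is an open interval $I\ni t_0$ such that, for all $t\in I$ and all sufficiently small $r$, the field $X_t$ enters $\Delta$ through the two slanted sides and leaves it through $e$. One unstable separatrix of $p$ then runs inside $\Delta$ from $p$ to an interior point of $e$.

We take $P=\Sigma\cup\{z^+,z^-\}$, so that $S$ has genus $g$ and $2g$ punctures. Let $c$ and $\delta$ be the boundaries of regular neighbourhoods of $e$ and $e^+$. These two curves intersect essentially. Choose $Z$ so that $\delta$ is very short on $Z$. Then $\delta$ belongs to a shortest marking, and $\ell_Z(c)\ge1$.

\subsection{Complex parameters}
The linear part of $X+\tau Y$ can be integrated explicitly. In the resulting conformal coordinate, the segment $e$ is seen from the saddle under an angle close to $\pi/(1+\lambda)$.

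\begin{prop}\label{prop:short}
Assume that $\lambda>8$, and let $\tau=t_0+i\eta$. For every sufficiently small $\eta$, and then for every sufficiently small $r$,
\[
\ell_\tau(c)\le\frac{4\pi^2}{\log\bigl((1+\lambda)/8\bigr)} .
\]
\end{prop}
\begin{proof}
Put $B=DY(p)$ and $A_\eta=A+i\eta B$. Evaluating the positive form $\det(Aw,Bw)$ on the coordinate axes gives $B_{12},B_{21}>0$. The matrix $A_\eta$ has eigenvalues $a_\eta\to a$ and $-b_\eta\to-b$ as $\eta\to0$. Its eigen-covectors are $\xi=x+\epsilon y$ and $\zeta=y+\epsilon'x$, where
\[
\epsilon=\frac{i\eta B_{12}}{a+b}+O(\eta^2),\qquad
\epsilon'=-\frac{i\eta B_{21}}{a+b}+O(\eta^2).
\]
For small $\eta$, the map $\xi:\R^2\to\C$ is an orientation-preserving isomorphism. Moreover, the form
\[
\im(\zeta\bar\xi)=x^2\im\epsilon'-y^2\im\epsilon+xy\im(\epsilon'\bar\epsilon)
\]
is negative definite. Thus $\zeta/\xi$ takes values in the lower half-plane. Using the principal branch of the logarithm, we can define on $\R^2\setminus\{0\}$
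\[
G=\xi\,(\zeta/\xi)^{\kappa_\eta},\qquad
\kappa_\eta=\frac{a_\eta}{a_\eta+b_\eta}\longrightarrow\kappa=\frac1{1+\lambda}.
\]
Since $(1-\kappa_\eta)a_\eta=\kappa_\eta b_\eta$, the complex vector field $w\mapsto A_\eta w$ annihilates $G$. Hence $G$ is holomorphic for the conformal structure defined by this linear field.

The function $G$ is positively homogeneous of degree one and does not vanish, so it has no critical point. It has the same winding number as $\xi$, namely one. Therefore $G$ is a conformal diffeomorphism onto $\C^*$ which takes rays to rays.

Let $e_1=\{1\}\times[-1,1]$. As $\eta\to0$, the branch $\log G=\log\xi+\kappa_\eta\log(\zeta/\xi)$ tends to $0$ at $(1,1)$ and to $-i\pi\kappa$ at $(1,-1)$. So $G(e_1)$ is a polar graph over an interval of angles of length close to $\pi\kappa<\pi$. It is isotopic in $\C^*$, relative to its endpoints, to the straight segment between them.

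For small $\eta$ this segment lies in the disc $\{|z-1|<4\kappa\}$. The annulus
\[
\mathcal A=G^{-1}\{4\kappa<|z-1|<1/2\}
\]
thus has modulus $m=\frac1{2\pi}\log\frac1{8\kappa}$, and its core is isotopic to the curve surrounding $e_1$ in the plane punctured at $0$ and $(1,\pm1)$.

Now fix $\eta$ and let $r\to0$. The fields $r^{-1}(X+\tau Y)(rw)$ converge to $A_\eta w$ uniformly on compact sets. For small $r$, the annulus $r\mathcal A$ therefore has modulus at least $m/2$ in $M_\tau\setminus P$, and its core is $c$. By the Schwarz lemma, $\ell_\tau(c)\le2\pi/m$, which is the stated bound.
\end{proof}

\subsection{Transitive parameters}
In contrast, $c$ cannot be short in the limit group of a transitive flow. The reason is that the separatrix passes between $z^+$ and $z^-$ immediately after leaving $p$, whatever the flow does afterwards.

\begin{prop}\label{prop:long}
There is $\epsilon_0>0$, depending only on $g$, such that $\ell_{\rho_t}(c)\ge\epsilon_0$ for almost every $t\in I$ for which $X_t$ is transitive.
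\end{prop}
\begin{proof}
Let $t$ satisfy Lemma~\ref{lem:KS} and Proposition~\ref{prop:ending}. We will bound $d_W(\nu_t,\delta)$ for every $W$ adjacent to $c$.

\smallskip
\noindent{\it Approximating the lamination.}
Consider the separatrix which leaves $p$ through $\Delta$. It does not hit $z^\pm$: otherwise the curve surrounding the corresponding leaf segment would have zero intersection with $\F_t$, whereas $\nu_t$ is filling.

Since the separatrix is dense, it has crossings $y_n\in e$ which tend to $z^+$, each closer to $z^+$ than all the earlier crossings. Let $\sigma_n$ be the simple arc which follows the separatrix from $p$ to $y_n$ and then follows $e$ to $z^+$. Let $\delta_n$ be the boundary of a regular neighbourhood of $\sigma_n$.

The number $i(\delta_n,\F_t)$ is at most twice the transverse measure of $[y_n,z^+]$, so it tends to zero. Every projective limit of the $\delta_n$ therefore has support $\nu_t$. By (P2), for each $W$ the distance $d_W(\delta_n,\nu_t)$ is bounded in terms of $g$, for large $n$ along a subsequence.

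\smallskip
\noindent{\it Minimal position.}
Represent $c$ as the boundary of a thin disc $D$ around $e$. Each component of $\sigma_n\cap D$ separates $z^+$ from $z^-$ or ends at $z^+$, so it is essential in $D\cap S$.

Suppose that a component of $\sigma_n\setminus D$ formed a bigon with $c$. It comes from an orbit segment between two consecutive crossings of $e$. Together with a subarc of $e$, this segment would form a simple loop which is null-homotopic in $M$. The disc bounded by this loop would be forward or backward invariant, contradicting transitivity.

Hence $\sigma_n$ is in minimal position with $c$. So is $e^+$, which crosses $c$ once.

\smallskip
\noindent{\it Projections.}
The initial subarcs of $\sigma_n$ and $e^+$, from $p$ to $c$, both lie in $\Delta$. They are therefore isotopic in $S\setminus D$.

Let $W$ be a non-annular subsurface adjacent to $c$. Since $D\cap S$ is a pair of pants, $W$ lies outside $D$. The common subarc ends on $c$, so it meets $W$ essentially. Thus $d_W(\sigma_n,e^+)$ is bounded.

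Now let $W$ be the annulus around $c$. In the annular cover, consider the lifts of $\sigma_n$ and $e^+$ whose first crossing with the preimage of $c$ lies on the core. Let $\widehat D$ be the component of the preimage of $D$ which they then enter. The lift of $e^+$ ends at a puncture of $\widehat D$. The lift of $\sigma_n$ is disjoint from it until it leaves $\widehat D$ through another boundary component, and it never comes back, by minimal position. The two lifts are thus disjoint, and $d_W(\sigma_n,e^+)$ is again bounded.

\smallskip
\noindent{\it Conclusion.}
The curves $\delta_n$ and $\delta$ are disjoint from $\sigma_n$ and $e^+$ respectively. Each surrounds exactly one of the two punctures surrounded by $c$, together with $p$, so each crosses $c$ essentially. By (P1) and the bounds above, $d_W(\nu_t,\delta)$ is bounded in terms of $g$ for every $W$ adjacent to $c$.

The same holds for $d_W(\nu_t,Z)$, since $\delta$ belongs to a shortest marking of $Z$. The proposition now follows from Theorem~\ref{thm:BCM}.
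\end{proof}

\section{Proof of the main results}\label{sec:proofs}
\subsection{Typical parameters}
With $\epsilon_0$ as in Proposition~\ref{prop:long}, set $\Lambda=8\exp(16\pi^2/\epsilon_0)$ for $g\ge2$. For $g\le1$ any $\Lambda>1$ will do.

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:structure}]
Let $E$ be the set of parameters for which $X_t$ is transitive. It is a Borel set. By Corollary~\ref{cor:trans}, almost every parameter outside $E$ is Morse--Smale.

Assume that $E$ has positive measure. By Lemma~\ref{lem:KS} and \S~\ref{sec:poincare}, all the zeros are saddles. If $g=1$ there are none, and we are done.

Let $g\ge2$, let $t_0$ be a Lebesgue density point of $E$, and let $p$ be a saddle of $X_{t_0}$ with ratio $\lambda>8$. Take $I$ as in Section~\ref{sec:saddle}. Then $\omega_{t_0+i\eta}(E\cap I)\to1$ as $\eta\to0$.

Fix $\tau=t_0+i\eta$, with $\eta$ small enough for Proposition~\ref{prop:short} and such that $\omega_\tau(E\cap I)\ge1/2$. Then fix $r$ small enough, and with it $P$, $c$ and $Z$. Applying in turn Proposition~\ref{prop:long}, \eqref{eq:poisson}, \eqref{eq:bers} and Proposition~\ref{prop:short}, we obtain
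\[
\frac{\epsilon_0}2
\le\int_\R\ell_{\rho_t}(c)\,d\omega_\tau(t)
=\ell_{\rho_\tau}(c)
\le2\ell_\tau(c)
\le\frac{8\pi^2}{\log\bigl((1+\lambda)/8\bigr)} .
\]
Hence $\lambda\le\Lambda$.

The family $-X-tY$ is also monotone. It has the same transitive parameters, and its ratios are the reciprocals of those of $X_t$. So all the ratios of $X_{t_0}$ lie in $[1/\Lambda,\Lambda]$. Almost every point of $E$ is a density point, so Theorem~\ref{thm:structure} follows. It contains Theorem~\ref{thm:main}.
\end{proof}

\subsection{Prevalence and rotated fields}
\begin{proof}[Proof of Corollary~\ref{cor:prev}]
Let $\mathcal B$ be the Borel set of fields in $\mathcal U$ which are not Morse--Smale. The fields with a degenerate zero form a shy set. To see this, apply Sard's theorem in a finite-dimensional space of smooth fields which spans every tangent plane.

Countable unions of shy sets are shy \cite{HSY}, and $\mathfrak X^r(M)$ is separable. It thus suffices to show that every $X_0$ with non-degenerate zeros has a neighbourhood $U$ such that $\mathcal B\cap U$ is shy.

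Choose a smooth field $Y_0$ which vanishes at the zeros of $X_0$ and is $C^1$-close to $JX_0$. Choose a space $V_0$ of smooth fields such that evaluation at these zeros is an isomorphism from $V_0$ onto the sum of their tangent planes. Put $V=\R Y_0\oplus V_0$.

If $U$ is small and $X\in U$ has zero set $\Sigma$, there is a unique $Y_\Sigma\in Y_0+V_0$ vanishing on $\Sigma$. It is $C^1$-close to $JX$, so $X+tY_\Sigma$ is a monotone family.

Consider any translate $X_1+V$. Its intersection with $U$ has $C^1$ coordinates given by the position $\Sigma$ of the zeros and the coefficient of $Y_0$. The level sets of $\Sigma$ are open subsets of lines parallel to $Y_\Sigma$. By Theorem~\ref{thm:main} and Fubini's theorem, $\mathcal B\cap U$ has Lebesgue measure zero in $X_1+V$. Hence it is shy.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:rot}]
Up to a constant factor, the rotated field is $X+\tan\varphi\,JX$. Its linear part at $p$ has determinant $\det A$ and trace $R\cos(\varphi-\varphi_0)$, where $R^2=(\tr A)^2+(\tr JA)^2$ and $\varphi_0$ is a constant.

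If the ratio lies in $[1/\Lambda,\Lambda]$, the trace has absolute value at most $s=\sqrt{\Lambda|\det A|}$. The set of such $\varphi$ has measure at most $2\pi s/R$. Almost every other $\varphi$ is Morse--Smale by Theorem~\ref{thm:main}.
\end{proof}

\subsection{Further remarks and questions}\label{sec:remarks}
\subsubsection{Moderate ratios}
The limiting angle $\pi/(1+\lambda)$ of Proposition~\ref{prop:short} differs from its conservative value $\pi/2$ whenever $\lambda\ne1$. The threshold $\Lambda$ appears only because Theorem~\ref{thm:BCM} is a coarse estimate. We expect Theorem~\ref{thm:main} to hold for every saddle with ratio different from $1$. This would make Morse--Smale fields prevalent in all of $\mathfrak X^r(M)$ for $g\ge2$. Our method would need an exact replacement for the inequality in Proposition~\ref{prop:long}.

\subsubsection{The size of the exceptional set}
The null sets in Lemma~\ref{lem:limit} and in the density argument carry no quantitative information. It would be interesting to know whether the exceptional parameters in Theorem~\ref{thm:main} have Hausdorff dimension less than one.

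\subsubsection{Non-orientable surfaces}
A monotone family orients the surface, so our method does not apply to non-orientable surfaces. In particular, it does not address the $C^r$ density of Morse--Smale fields on them.

\end{document}
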